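\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\m}{\mathfrak{m}}
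\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[RFRS towers for quaternionic hyperbolic lattices]{Congruence RFRS towers for quaternionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arithmetic lattices in $\SO(n,1)$ defined by skew-hermitian forms over a quaternion algebra. We show that they have RFRS towers of congruence subgroups whenever the algebra splits at some prime above $2$. The required homomorphisms to $\Z$ come from a line bundle of index one on an abelian scheme that is not ordinary at $2$. As corollaries, these lattices are virtually left-orderable and virtually map onto $\Z$ with kernel of type $\mathrm{FP}(\Q)$, and many arithmetic $3$-manifolds without totally geodesic surfaces have fibered congruence covers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%--------------------------------------------------------
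\section{Introduction}

A \emph{RFRS tower} in a group $\Gamma_0$ is a chain of finite index subgroups $\Gamma_0\supset\Gamma_1\supset\cdots$ with trivial intersection such that
\[
 \ker\big(\Gamma_j\to H_1(\Gamma_j;\Q)\big)\subset\Gamma_{j+1}\qquad\text{for all } j.
\]
A group with such a tower is called RFRS. Agol \cite{Agol} introduced this condition and showed that it forces a hyperbolic $3$-manifold to fiber virtually. Kielak \cite{Kielak} and Fisher \cite{Fisher} found algebraic versions of his theorem that apply in all dimensions.

The usual way to prove that a hyperbolic lattice is virtually RFRS is to embed a finite index subgroup in a right-angled Artin or Coxeter group. This requires many subgroups of codimension one. They are available in dimension $3$ \cite{AgolHaken}, and for arithmetic manifolds containing totally geodesic hypersurfaces \cite{BHW}. In every odd dimension, however, there is a second family of arithmetic hyperbolic manifolds, defined by quaternion division algebras, which contain no such hypersurface. In this paper we construct RFRS towers for a large part of that family. Our towers consist of congruence subgroups, as in the work of Agol and Stover \cite{AS}.

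\subsection{Arithmetic hyperbolic lattices}\label{sec:lattices}

Let $F$ be a totally real field and let $n\geq2$. We consider $F$-groups $\bG$ that are isomorphic to $\SO(n,1)$ at one real place and compact at the others, and that are of one of the following kinds:
\begin{enumerate}[label=(\roman*)]
 \item $\bG$ is the special orthogonal group of a quadratic form over $F$;
 \item $n$ is odd and $\bG$ is the special unitary group of a skew-hermitian form of rank $(n+1)/2$ over a quaternion division algebra $D/F$ that splits at every real place.
\end{enumerate}
In case (i), the \emph{simplest type}, we put $D=M_2(F)$. For $n\neq3,7$ every arithmetic lattice in $\SO(n,1)$ arises from such a group. The lattices in case (ii) have no totally geodesic hypersurfaces of finite volume. See \cite{LM,BBKS} for these facts. A \emph{congruence subgroup} is a group $\bG(F)\cap K$ with $K\subset\bG(\A_{F,f})$ compact and open.

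\subsection{Main results}

We make one assumption on $\bG$:
\begin{equation}\label{hyp}\tag{$*$}
 \text{$D$ splits at some place $v$ of $F$ above $2$.}
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{hyp}. Then there is a RFRS tower $\Gamma_0\supset\Gamma_1\supset\cdots$ of congruence subgroups of $\bG(F)$, in which every $\Gamma_j$ is open in $\Gamma_0$ for the $v$-adic topology. In particular, every arithmetic subgroup of $\bG(F)$ is virtually RFRS.
\end{theorem}

\begin{remark}
We know of no earlier proof that a lattice of kind (ii) with $n\geq5$ is virtually RFRS, with or without the congruence condition. These lattices have congruence subgroups with infinite abelianization by Li--Millson \cite{LM} and Raghunathan--Venkataramana \cite{RV}. A RFRS tower requires more: prescribed finite quotients must factor through the torsion-free part of the abelianization.

The closest earlier work is \cite{AS}. There a congruence RFRS tower is built from one congruence subgroup of $p$-power level whose abelianization has no $p$-torsion. This condition is checked case by case, notably for $\mathrm{O}(4,1;\Z)$, which covers the Bianchi groups of $\Q(\sqrt{-d})$ with $d\not\equiv-1\bmod 8$. Our argument needs no information about torsion.
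\end{remark}

\begin{corollary}\label{cor:group}
Assume \eqref{hyp}, let $n\geq3$, and let $\Gamma\subset\bG(F)$ be arithmetic.
\begin{enumerate}[label=(\alph*),font=\upshape]
 \item $\Gamma$ is virtually locally indicable and virtually left-orderable.
 \item Some congruence subgroup of $\bG(F)$ maps onto $\Z$ with finitely generated kernel.
 \item If $n$ is odd, some finite index subgroup of $\Gamma$ maps onto $\Z$ with kernel of type $\mathrm{FP}(\Q)$.
\end{enumerate}
\end{corollary}

Agol and Stover ask which commensurability classes of rank one arithmetic lattices have property (b) \cite[Question 1]{AS}. Part (c) was known for the simplest type \cite{Fisher}. In dimension $3$ we obtain fibrations of manifolds.

\begin{corollary}\label{cor:three}
Let $M$ be an arithmetic hyperbolic $3$-orbifold whose invariant trace field $k$ is a quadratic extension of a totally real field $F$. Suppose that for some place $v\mid2$ of $F$, the invariant quaternion algebra of $M$ ramifies at an even number of places above $v$. Then $M$ has a congruence cover that fibers over the circle.
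\end{corollary}

The condition at $v$ holds, for instance, if the algebra is unramified above $2$.

\begin{remark}
We do not know whether Theorem \ref{thm:main} holds when $D$ ramifies at every place above $2$; see Remark \ref{rem:hyp}. It fails for the trialitarian lattices in dimension $7$, whose congruence subgroups have finite abelianization \cite{BC}.
\end{remark}

\subsection{Ideas of proof}

Following \cite{RV}, we embed $\bG$ in a unitary group of signature $(N,1)$ over a CM field. A congruence subgroup $\Gamma$ of the unitary group acts on a CM abelian variety $A$. It preserves a line bundle $\cL$ whose only cohomology is $H^1(A,\cL)$. Restricting a class in this space to an invariant affine subscheme produces a $1$-cocycle on $\Gamma$. These cocycles are algebraic counterparts of Kazhdan's theta classes \cite{Kazhdan}. The idea of describing indefinite theta series through non-ample line bundles comes from work announced by Kallal and Venkatesh \cite{KV}, and equivariant coherent cohomology of abelian schemes is used in a related way by Kings and Sprang \cite{KS}. We use no results from either source.

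We work over a $2$-adic ring and use the involution $\iota=[-1]$. A localization argument, in the spirit of Smith theory as used in \cite{TV}, attaches to each $\iota$-invariant local section $c$ of $\cL$ a cocycle $\theta$ with
\begin{equation}\label{eq:intro}
 \theta(\gamma)+\iota^*\theta(\gamma)=\gamma^*c-c.
\end{equation}
On a finite subgroup scheme of $A$, the right-hand side depends only on the class of $\gamma$ modulo a power of $2$. Our main new input is an invariant linear functional $\lambda$ for which \eqref{eq:intro} determines $\lambda(\theta(\gamma))$ modulo the maximal ideal. It is built from a subgroup scheme that is very close to being multiplicative without being so. Then $\lambda\circ\theta$ is a homomorphism to a torsion-free abelian group, and its reduction is a nontrivial congruence character.

As in \cite{AS}, conjugation by the commensurator now produces the tower. One character is enough, because it is nontrivial on a long root subgroup of an orthogonal group, and every small subgroup can be conjugated close to that root subgroup.

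Section \ref{sec:local} contains the $2$-adic arguments and Section \ref{sec:global} the global ones. Section \ref{sec:examples} gives examples.

%--------------------------------------------------------
\section{Group schemes over $2$-adic rings}\label{sec:local}

In this section we construct the functional $\lambda$ and the cocycle $\theta$. Let $\cO$ be the ring of integers of a finite extension of $\Q_2$, which we enlarge when necessary. We write $\m$ for its maximal ideal and $\kappa$ for its residue field, and we normalize $|2|=1/2$. All group schemes are commutative, and $\iota$ denotes inversion.

\subsection{Fourier expansions}

Let $C$ be a finite flat group scheme over $\cO$ of $2$-power order, with Cartier dual $C^\vee$. We enlarge $\cO$ so that both have constant generic fiber. The characters $X(C)=\Hom(C,\mathbb{G}_m)=C^\vee(\cO)$, which we write additively, form a basis of $\cO(C)[1/2]$. For $g\in\cO(C)$ and a function $\phi$ on $X(C)$ we write
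\[
 g=\sum_{x}\hat g(x)\,x,\qquad \pair{\phi}{g}=\sum_x\phi(x)\hat g(x).
\]
Thus $g(0)=\sum_x\hat g(x)$, and products correspond to convolutions. By the definition of Cartier duality, $\cO(C^\vee)$ is the ring of functions $\phi$ on $X(C)$ with $\pair{\phi}{\cO(C)}\subset\cO$. Put
\[
 R(C)=\max\{|\hat g(x)|: g\in\cO(C),\ x\in X(C)\}.
\]

If the cotangent module $\omega_C$ is $\bigoplus_i\cO/a_i$, the degree of $C$ is defined by $|\prod_i a_i|=2^{-\deg C}$. We use the following facts \cite{Fargues}. The degree is additive in short exact sequences, and $\deg C+\deg C^\vee=\log_2\#C$. If $C$ is the kernel of an isogeny $B\to B'$ of $2$-divisible groups, then $\omega_C$ is the cokernel of $\omega_{B'}\to\omega_B$. The different of $\cO(C)$ is generated by $\prod_ia_i$.

The indicator function of a point of $X(C)$ lies in the inverse different of $\cO(C^\vee)$. Hence
\begin{equation}\label{eq:R}
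 1\leq R(C)\leq 2^{\deg C^\vee}.
\end{equation}

\subsection{Almost multiplicative subgroups}\label{sec:almost}

Let $F_v/\Q_2$ be an extension of degree $f$ with ring of integers $\cO_v$, and let $E_v/F_v$ be a quadratic field extension. Let $B$ be a $2$-divisible group over $\cO$ with an action of the integers of $E_v$. We assume that its rational Tate module is $E_v$, and that $\omega_{B^\vee}\otimes\C_2$ is free of rank one over $F_v\otimes_{\Q_2}\C_2$.

Then $B$ and $B^\vee$ have dimension $f$. Both are connected, because the rational Tate module of the identity component is a nonzero $E_v$-subspace of a line. For an $\cO_v$-lattice $T\subset E_v$, let $B_T$ be the isogenous group with Tate module $T$. The next lemma is a weak form of the existence of canonical subgroups.

\begin{lemma}\label{lem:almost}
There are an $\cO_v$-lattice $T$ and an $\cO_v$-stable finite flat subgroup $C\subset B_T[8]$ such that $C(\cO)\cong\cO_v/8$, the dual $C^\vee$ is connected, and $R(C)^4\leq2$.
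\end{lemma}

\begin{proof}
Choose an $F_v$-basis $w,w'$ of $E_v$, and put $T_k=8^{-k}\cO_vw\oplus\cO_vw'$ and $B_k=B_{T_k}$. Let $C_k$ be the kernel of $B_0\to B_k$. It has order $2^{3kf}$.

The Hodge--Tate maps $\alpha:T_k\to\omega_{B_k^\vee}\otimes\cO_{\C_2}$ are compatible with isogenies, and the induced map $E_v\otimes\C_2\to\omega_{B^\vee}\otimes\C_2$ is surjective \cite{Tate}. So $\alpha(w)$ generates the target over $E_v\otimes\C_2$. The target is free of rank one over $F_v\otimes\C_2$, so $E_v$ acts on it through that algebra. Therefore $\alpha(\cO_vw)$ spans a lattice of full rank $f$. Since $\omega_{B_k^\vee}\otimes\cO_{\C_2}$ contains $8^{-k}$ times this lattice, we get $\deg C_k^\vee\geq3kf-c_0$ with $c_0$ independent of $k$. Hence $\deg C_k\leq c_0$. By additivity,
\[
 \epsilon_k:=\deg\ker(B_{k-1}\to B_k)\longrightarrow0.
\]

Let $C\subset B_k[8]$ be the kernel of the isogeny $B_k\to B_{k-1}$ whose composite with $B_{k-1}\to B_k$ is $[8]$. Its group of points is $8^{-1}\cO_vw'/\cO_vw'$. We have $\deg C=3f-\epsilon_k$, so $\deg C^\vee=\epsilon_k$, and \eqref{eq:R} gives $R(C)^4\leq2$ for large $k$. Finally $C^\vee$ is a quotient of the connected group $B_k^\vee[8]$.
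\end{proof}

\subsection{The main congruence}

Fix $T$ and $C$ as in Lemma \ref{lem:almost}. Let $Y=B_T[8]\times B_T[8]$. For $a\in\cO_v$ define an automorphism of $Y$ by
\[
 \sigma_a(P_1,P_2)=(P_1,P_2+2aP_1).
\]

\begin{proposition}\label{prp:key}
There are an element $t\in\cO(Y)$, an $\cO$-linear map $\lambda:\cO(Y)\to\cO[1/2]$ invariant under every $\sigma_a^*$, and an additive map $\chi:\cO_v\to\kappa$ with $\chi(1)=1$, with the following property. Let $u\in\cO(Y)$ be $\iota$-invariant and put $c=u\cdot t\cdot\iota^*t$. If $a\in\cO_v$ and $\theta\in\cO(Y)$ satisfy
\begin{equation}\label{eq:rel}
 \theta+\iota^*\theta=\sigma_a^*c-c,
\end{equation}
then $\lambda(\theta)\in\cO$ and $\lambda(\theta)\equiv u(0)\chi(a)\bmod\m$.
\end{proposition}

\begin{proof}
The subgroup $C\times C\subset Y$ is stable under $\sigma_a$. Its character group $X=X(C)^2$ is free over $\Z/8$, and $\sigma_a$ acts on it by
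\[
 \sigma_a^*(x',x'')=(x'+2ax'',x'').
\]
For $g\in\cO(Y)$ we define $\hat g$ and $\pair{\phi}{g}$ by restricting $g$ to $C\times C$. The number $R=R(C\times C)\leq R(C)^2$ satisfies $R^2\leq2$. We write $[r]$ for any quantity of absolute value at most $r$. We regard homomorphisms to $\Z/4$ as functions with values in $\{0,1,2,3\}$.

\smallskip\noindent\emph{Step 1: three estimates.}
If two integer-valued functions on $X$ are congruent modulo $4$, their pairings with any $g$ differ by $[R/4]$, hence by $[1/2]$. Next let $y:X\to\Z/4$ be a homomorphism and put $b=\binom y2$. Then $y$ is additive modulo $4$, and
\[
 b(x_1+x_2)\equiv b(x_1)+b(x_2)+y(x_1)y(x_2)\pmod 2.
\]
Expanding the convolution and using $R^2\leq2$, we get
\begin{align}
 \pair{y}{gh}&=g(0)\pair{y}{h}+h(0)\pair{y}{g}+[1/2],\label{eq:d1}\\
 \pair{b}{gh}&=\pair{y}{g}\pair{y}{h}+[1]\qquad\text{if }g(0)=h(0)=0.\label{eq:d2}
\end{align}

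\smallskip\noindent\emph{Step 2: the choice of $t$ and $\chi$.}
Let $\rho$ be the maximum of $|\pair{y}{g}|$ over all homomorphisms $y:X(C)\to\Z/4$ and all $g\in\cO(C)$. The ring $\cO(C^\vee)$ is local, so each of its elements is constant modulo $\m$ as a function on $X(C)$. A surjective $y$ takes the values $0$ and $1$, so it does not belong to $\cO(C^\vee)$. Hence
\begin{equation}\label{eq:rho}
 1<\rho\leq R.
\end{equation}
Fix $y$ and $t\in\cO(C)$ attaining the maximum. Since $\pair{y}{1}=0$, we may assume $t(0)=0$. Lift $t$ to $B_T[8]$ and pull it back to $Y$ by the second projection. Define homomorphisms $X\to\Z/4$ by
\[
 y'(x',x'')=y(x'),\qquad y_a(x',x'')=y(ax'').
\]
Their pairings with any element of $\cO(Y)$ are $[\rho]$. Put $\tau_a=\pair{y_a}{t}$. Then $|\tau_1|=\rho$ and $\tau_{a+a'}=\tau_a+\tau_{a'}+[1/2]$. As $\kappa$ has characteristic $2$, the map
\[
 \chi(a)=(\tau_a/\tau_1)^2\bmod\m
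\]
is additive, and $\chi(1)=1$.

\smallskip\noindent\emph{Step 3: the choice of $\lambda$.}
Let $X_{\mathrm{odd}}\subset X$ be the set where $y'$ is odd. It is stable under $-1$ and under the group $\{\sigma_a^*\}$. If $\sigma_a^*x=-x$, then $2x''=0$, so $2x'=0$ and $y'(x)=0$. Thus $-1$ acts freely on the set of $\{\sigma_a^*\}$-orbits in $X_{\mathrm{odd}}$. Choose one orbit from each opposite pair, and let $\phi:X\to\{0,1\}$ be the indicator function of their union. Then
\[
 \lambda(g)=-\tau_1^{-2}\pair{\phi}{g}
\]
is invariant under every $\sigma_a^*$. By \eqref{eq:rho}, it remains to show that \eqref{eq:rel} implies
\begin{equation}\label{eq:goal}
 \pair{\phi}{\theta}=-u(0)\tau_a^2+[\rho].
\end{equation}

\smallskip\noindent\emph{Step 4: proof of \eqref{eq:goal}.}
We have $\phi(x)+\phi(-x)\equiv y'(x)\bmod2$, so $2\phi-y'$ is an even function modulo $4$. It vanishes on the fixed points $X[2]=4X$ of $-1$. Hence there is $\psi:X\to\Z$ with
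\[
 2\phi(x)-y'(x)\equiv\psi(x)+\psi(-x)\pmod4.
\]
Put $\xi=\psi\circ\sigma_a^*-\psi$. Pairing with $\theta$ and using \eqref{eq:rel} gives
\begin{equation}\label{eq:split}
 2\pair{\phi}{\theta}=\pair{y'}{\theta}+\pair{\xi}{c}+[1/2].
\end{equation}

Consider the first term on the right. Both $\iota$ and $\sigma_a$ are the identity on the flat subgroup $Y[2]$, so \eqref{eq:rel} shows that $\theta$ vanishes on $Y[2]$. Therefore $\theta=\sum_ig_i\cdot(h_i\circ2)$ with $g_i,h_i\in\cO(Y)$ and $h_i(0)=0$, where $2$ denotes the doubling map. We have $\pair{y'}{h_i\circ2}=2\pair{y'}{h_i}+[1/2]$, so \eqref{eq:d1} gives
\begin{equation}\label{eq:first}
 \pair{y'}{\theta}=[\rho/2].
\end{equation}

For the second term put $b=\binom{y_a}{2}$. Since $\phi$ is invariant and $y'\circ\sigma_a^*\equiv y'+2y_a\bmod4$, we have
\[
 \xi(x)+\xi(-x)\equiv2y_a(x)\equiv2b(x)+2b(-x)\pmod4.
\]
So $\xi-2b$ is odd modulo $4$, and it vanishes on $X[2]$. As $\hat c$ is even,
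\begin{equation}\label{eq:second}
 \pair{\xi}{c}=2\pair{b}{c}+[1/2].
\end{equation}
Finally, \eqref{eq:d2}, \eqref{eq:d1} and $|\tau_a|\leq2$ give
\begin{align*}
 \pair{b}{c}&=\pair{y_a}{ut}\pair{y_a}{\iota^*t}+[1]\\
 &=\big(u(0)\tau_a+[1/2]\big)\big(-\tau_a+[1/2]\big)+[1]=-u(0)\tau_a^2+[1].
\end{align*}
Substituting this, \eqref{eq:first} and \eqref{eq:second} in \eqref{eq:split} and dividing by $2$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Cocycles from abelian schemes}

Let $A$ be an abelian scheme over $\cO$; it is projective. Let $U$ be the spectrum of the semilocal ring of $A$ at the closed points of $A[2]$. It contains $A[2]$ and is stable under all group automorphisms of $A$.

\begin{lemma}\label{lem:smith}
Let a group $\Gamma$ act on $A$ by group automorphisms, and let $\cL$ be a $\Gamma\times\langle\iota\rangle$-equivariant line bundle. Assume that $H^i(A,\cL)=0$ for $i\neq1$ and that $\Gamma$ acts trivially on $H^1(A,\cL)$. Then for each $\iota$-invariant $c\in\cL(U)$ there is a map $\theta:\Gamma\to\cL(U)$ such that
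\[
 \theta(\gamma\gamma')=\gamma'^*\theta(\gamma)+\theta(\gamma'),\qquad
 \theta(\gamma)+\iota^*\theta(\gamma)=\gamma^*c-c.
\]
\end{lemma}

\begin{proof}
The map $j:U\to A$ is affine and $\cL\to j_*j^*\cL$ is injective. Its cokernel $\mathcal{Q}$ has zero stalks along $A[2]$. As $U$ is affine, the long exact sequence gives $H^i(A,\mathcal{Q})=0$ for $i>0$, together with an equivariant exact sequence
\begin{equation}\label{eq:ext}
 0\to\cL(U)\to H^0(A,\mathcal{Q})\to H^1(A,\cL)\to0.
\end{equation}

Let $\pi:A\to A/\iota$ be the quotient map, let $\mathcal{F}=\pi_*\mathcal{Q}$, and let $\mathcal{F}^\pm=\ker(1\mp\iota^*)$. We claim that the sequences
\[
 0\to\mathcal{F}^\mp\to\mathcal{F}\xrightarrow{1\pm\iota^*}\mathcal{F}^\pm\to0
\]
are exact. Along $\pi(A[2])$ all stalks vanish. Elsewhere $\pi$ is an \'etale double cover, so locally there is a function $g$ with $g+\iota^*g=1$. A local section $s$ of $\mathcal{F}^\pm$ then equals $(1\pm\iota^*)(gs)$, which proves the claim.

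Since $\mathcal{F}$ has no higher cohomology, we obtain
\[
 H^1(\mathcal{F}^-)\cong H^2(\mathcal{F}^+)\cong H^3(\mathcal{F}^-)\cong\cdots,
\]
and these groups vanish because $A/\iota$ is noetherian of finite dimension. Hence $c=s+\iota^*s$ for some $s\in H^0(A,\mathcal{Q})$. Put $\theta(\gamma)=\gamma^*s-s$. This lies in $\cL(U)$ by \eqref{eq:ext}, and it satisfies both identities.
\end{proof}

%--------------------------------------------------------
\section{Lifting congruence characters}\label{sec:global}

In this section we lift one congruence character of a unitary group to characteristic zero, and we deduce the results of the introduction.

\subsection{Unitary groups}\label{sec:unitary}

Let $E/F$ be a CM extension and let $v\mid2$ be a place of $F$ that does not split in $E$. Let $(V,h)$ be a hermitian space over $E$ of signature $(N,1)$ at one real place of $F$ and positive definite at the others. Put $\bH=\SU(V,h)$.

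We assume that $V\otimes_FF_v$ has an $E_v$-basis $e_1,\dots,e_r,e_1',\dots,e_r'$, where $r\geq3$, with
\[
 h(e_i,e_j)=h(e_i',e_j')=0,\qquad h(e_i,e_j')=\delta_{ij}.
\]
Its $F_v$-span $V_0$ is a split quadratic space, and $\SO(V_0)\subset\bH(F_v)$. For $a\in\cO_v$ let $z_a\in\SO(V_0)$ be given by
\[
 e_1\mapsto e_1+2ae_2,\qquad e_2'\mapsto e_2'-2ae_1',
\]
with the other basis vectors fixed. These elements form a compact group $Z$.

\begin{theorem}\label{thm:lift}
There are compact open subgroups $K_v\subset\bH(F_v)$ and $K^v\subset\bH(\A_{F,f}^v)$ with $Z\subset K_v$, and a continuous homomorphism $\chi:K_v\to\kappa$ with $\chi(z_1)=1$, such that the restriction of $\chi$ to $\Gamma_K=\bH(F)\cap K_vK^v$ lifts to a homomorphism $\Gamma_K\to\cO$.
\end{theorem}

\subsection{Line bundles of index one}

Choose $\delta\in E^\times$ with $\bar\delta=-\delta$, and consider the symplectic form
\[
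 (x,y)=\operatorname{Tr}_{E/\Q}\big(\delta h(x,y)\big)
\]
on $V$. A CM type $\Phi$ of $E$ makes $V_\R=V\otimes_\Q\R$ a complex vector space, and $(\ ,\ )$ is the imaginary part of a hermitian form $\mathsf{H}$. Changing $\Phi$ at a real place of $F$ exchanges the numbers of positive and negative eigenvalues of $\mathsf{H}$ at that place. We choose $\Phi$ so that $\mathsf{H}$ has exactly one negative eigenvalue.

For $x\in V$ define an operator on functions on $V_\R$ by
\[
 (\mathsf{T}_xs)(w)=e^{-\pi\mathsf{H}(w,x)-\pi\mathsf{H}(x,x)/2}s(w+x).
\]
These operators satisfy the Heisenberg relations for $(\ ,\ )$. Call a $\Z$-lattice $\Lambda\subset V$ \emph{even} if $(\Lambda,\Lambda)\subset2\Z$. In that case $\mathsf{T}$ is an action of $\Lambda$, and it defines a symmetric line bundle $L_\Lambda$ on $A_\Lambda=V_\R/\Lambda$, rigidified at the origin. This is the Appell--Humbert bundle of $\mathsf{H}$ with trivial semicharacter. These bundles are compatible with pullback under the isogenies given by inclusions of lattices. By the index theorem and Riemann--Roch \cite[\S16]{Mumford},
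\begin{equation}\label{eq:index}
 H^i(A_\Lambda,L_\Lambda)=0\quad(i\neq1),\qquad\dim H^1(A_\Lambda,L_\Lambda)=[\Lambda^\vee:\Lambda]^{1/2},
\end{equation}
where $\Lambda^\vee$ is the dual lattice.

Let $\cH=\varinjlim_\Lambda H^1(A_\Lambda,L_\Lambda)$. The operators $\mathsf{T}_x$ act on $\cH$, and $\cH^\Lambda=H^1(A_\Lambda,L_\Lambda)$. Every vector is fixed by a lattice, so $\cH$ is a smooth representation of the Heisenberg group of $V\otimes_\Q\A_f$. By the Stone--von Neumann theorem it is a multiple of the Schr\"odinger representation, and \eqref{eq:index} shows that the multiplicity is one. The metaplectic cover splits over unitary groups \cite[Ch.~3]{MVW}. So $\cH$ carries a smooth Weil representation $\omega$ of $\bH(\A_{F,f})$, with $\omega(g)\mathsf{T}_x\omega(g)^{-1}=\mathsf{T}_{gx}$.

\begin{lemma}\label{lem:weil}
The action of $\bH(F)$ on $\cH$ induced by $s\mapsto s\circ g^{-1}$ is the restriction of $\omega$.
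\end{lemma}

\begin{proof}
Both actions conjugate $\mathsf{T}_x$ to $\mathsf{T}_{gx}$. By Schur's lemma they differ by a character of $\bH(F)$. The special unitary group of a hermitian form in at least three variables over a number field has no proper noncentral normal subgroup \cite[Theorem 9.5]{PR}. Hence the character is trivial.
\end{proof}

The varieties $A_\Lambda$ are isogenous to powers of the CM abelian variety $(E\otimes\R)/\cO_E$ of type $\Phi$. They are defined over $\overline\Q$, as are their homomorphisms and symmetric line bundles, and they have potentially good reduction \cite{ST}. Fix an embedding $\overline\Q\to\overline\Q_2$. After enlarging $\cO$, any finite number of them extend to abelian schemes over $\cO$. Homomorphisms and rigidified line bundles extend uniquely. We keep the notation $A_\Lambda$ for the abelian scheme, and write $\cL_\Lambda$ for the extension of $L_\Lambda$.

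On the special fiber $\cL_\Lambda$ has nonzero Euler characteristic, so it has cohomology in a single degree \cite[\S16]{Mumford}. By cohomology and base change and \eqref{eq:index}, $H^i(A_\Lambda,\cL_\Lambda)$ is zero for $i\neq1$ and is a free $\cO$-module for $i=1$.

\subsection{Proof of Theorem \ref{thm:lift}}

Let $B$ be the $v$-part of the $2$-divisible group of $(E\otimes\R)/\cO_E$. A CM type contains exactly one embedding above each embedding of $F$, so $B$ satisfies the assumptions of Subsection \ref{sec:almost}. Take $T$ from Lemma \ref{lem:almost}, and $Y,t,\lambda,\chi$ from Proposition \ref{prp:key}.

\subsubsection{The lattices}
The subspaces $P=E_ve_1\oplus E_ve_2$ and $P'=E_ve_1'\oplus E_ve_2'$ of $V\otimes\Q_2$ are isotropic and dual to each other. Put
\[
 \Lambda_P=Te_1\oplus Te_2,\qquad\Lambda_{P'}=\{x\in P':(\Lambda_P,x)\subset2\Z_2\}.
\]
Choose a $\Z_2$-lattice $\Lambda''$ in the orthogonal complement of $P\oplus P'$ with $(\Lambda'',\Lambda'')\subset2\Z_2$. Let $\Lambda,\Lambda_1,\Lambda_2$ be even lattices that agree away from $2$ and whose $2$-adic completions are, respectively,
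\[
 \Lambda_P\oplus\Lambda_{P'}\oplus\Lambda'',\qquad
 \Lambda_P\oplus8\Lambda_{P'}\oplus\Lambda'',\qquad
 8^{-1}\Lambda_P\oplus8\Lambda_{P'}\oplus\Lambda''.
\]
Write $A=A_\Lambda$ and $\cL=\cL_\Lambda$, and consider the isogenies
\[
 A\xleftarrow{\ p_1\ }A_{\Lambda_1}\xrightarrow{\ p_2\ }A_{\Lambda_2}.
\]

An $E\otimes\Q_2$-linear map that respects the Tate modules of these CM abelian varieties is a $\Z_2$-linear combination of homomorphisms. It therefore induces a map of $2$-divisible groups over $\cO$. In particular the summand $\Lambda_P$ exhibits $B_T\times B_T$ as a direct factor of both $A[2^\infty]$ and $A_{\Lambda_1}[2^\infty]$. This identifies $Y$ with $\ker p_2$, and $p_1$ embeds it in $A$. As $Y$ is connected, it is a closed subscheme of $U$.

The identity $p_1^*\cL=p_2^*\cL_{\Lambda_2}$ and the rigidification of $\cL_{\Lambda_2}$ give a trivialization
\begin{equation}\label{eq:triv}
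 \cL|_Y\cong\cO_Y.
\end{equation}
Isomorphisms of rigidified line bundles are unique. Hence \eqref{eq:triv} is equivariant for $\iota$ and for every element of $\bH(F)$ that preserves the three lattices.

\subsubsection{The level}
We claim that $Z$ acts trivially on $\cH^\Lambda$. Write $\cH=\mathcal{S}(P)\otimes\cH''$, where $\mathcal{S}(P)$ is the Schr\"odinger model for $P\oplus P'$. The group $Z$ lies in the copy of $\SL_2(F_v)$ that acts on $F_ve_1\oplus F_ve_2$, and dually on $F_ve_1'\oplus F_ve_2'$. This group is perfect, so $\omega$ restricts to its linear action on $\mathcal{S}(P)$. The vectors of $\mathcal{S}(P)$ fixed by $\Lambda_P\oplus\Lambda_{P'}$ are the functions on $\frac12\Lambda_P/\Lambda_P$. Each $z_a$ acts trivially on this set, which proves the claim.

Choose compact open subgroups $K_1\subset\bH(F_v)$ and $K^v\subset\bH(\A_{F,f}^v)$ so small that $K_1K^v$ preserves the three lattices and acts trivially on $\Lambda_2/\Lambda_1$ and on the finite-dimensional space $\cH^\Lambda$. As $Z$ is compact, we may assume that it normalizes $K_1$. Put $K_v=K_1Z$; it also preserves the three lattices.

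An element of $K_1z_a$ acts on $\Lambda_2/\Lambda_1=Y(\cO)$ as $\sigma_a$, and this determines $a$ modulo $4$. The additive map $\chi$ kills $2\cO_v$. So $\chi(K_1z_a)=\chi(a)$ defines a continuous homomorphism $K_v\to\kappa$ with $\chi(z_1)=1$.

\subsubsection{The lift}
By Lemma \ref{lem:weil}, the group $\Gamma_K$ acts trivially on $\cH^\Lambda$, and hence on the free module $H^1(A,\cL)$. So Lemma \ref{lem:smith} applies to $\Gamma_K$.

Since $\Lambda$ is even, there is a symmetric rigidified line bundle $\mathcal{M}$ on $A$ with hermitian form $\mathsf{H}/2$, and $\cL=\mathcal{M}\otimes\iota^*\mathcal{M}$. The action of $\iota$ exchanges the two factors. As $U$ is semilocal, $\mathcal{M}(U)$ has a generator $s$, and $s\otimes\iota^*s$ is an $\iota$-invariant generator of $\cL(U)$. Under \eqref{eq:triv} it restricts to an $\iota$-invariant unit $u\in\cO(Y)$. Lift $t$ to $\tilde t\in\cO(U)$ and put
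\[
 c=\tilde t\cdot\iota^*\tilde t\cdot s\otimes\iota^*s.
\]
Let $\theta$ be the cocycle that Lemma \ref{lem:smith} attaches to $c$, and define
\[
 \eta(\gamma)=u(0)^{-1}\lambda\big(\theta(\gamma)|_Y\big),\qquad\gamma\in\Gamma_K.
\]
If $\gamma\in K_1z_a$, then $\gamma$ acts on $Y$ as $\sigma_a$, because it does so on the generic fiber. Since $\lambda$ is invariant, the cocycle identity shows that $\eta$ is a homomorphism. Moreover $\theta(\gamma)|_Y$ satisfies \eqref{eq:rel}. By Proposition \ref{prp:key}, $\eta(\gamma)\in\cO$ and $\eta(\gamma)\equiv\chi(\gamma)\bmod\m$. \qed

\subsection{From one character to a tower}

We keep the notation of Theorem \ref{thm:lift}.

\begin{lemma}\label{lem:contract}
There is a compact open subgroup $J_0\subset\SO(V_0)$ with the following property. For every nontrivial closed subgroup $J\subset J_0$ there is $g\in\SO(V_0)$ such that $gJg^{-1}\subset K_v$ and $\chi(gJg^{-1})\neq0$.
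\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the maximum norm on matrices in the chosen basis. Suppose the lemma is false. Then there are nontrivial compact subgroups $J_i$, $i\geq1$, for which no such $g$ exists and for which $\epsilon_i=\max_{\gamma\in J_i}\|\gamma-1\|$ tends to $0$.

For an endomorphism $W$ of $V_0$, let $\mu(W)$ be the coefficient of $e_2$ in $We_1$. The functional $\mu$ is nonzero on the simple Lie algebra $\mathfrak{so}(V_0)$, and the group $\Omega=\SO(V_0)\cap\GL_{2r}(\cO_v)$ is Zariski dense. So no nonzero $\Omega$-orbit in $\mathfrak{so}(V_0)$ lies in $\ker\mu$. By compactness of the unit sphere there is $c_1>0$ with
\[
 \max_{k\in\Omega}|\mu(kWk^{-1})|\geq c_1\|W\|,\qquad W\in\mathfrak{so}(V_0).
\]
We apply this to $\log\gamma=\gamma-1+O(\|\gamma-1\|^2)$. For large $i$, after conjugating $J_i$ by an element of $\Omega$, the maximum of $|\mu(\gamma)|$ on $J_i$ lies between $c_1\epsilon_i$ and $\epsilon_i$. Let $\gamma_i\in J_i$ attain this maximum.

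Choose $d_1,d_2\in F_v^\times$ with $d_2/d_1=2/\mu(\gamma_i)$ and $1/4\leq|d_1d_2|\leq1$. Then $|d_2|$ and $|d_1|^{-1}$ are comparable to $\epsilon_i^{-1/2}$. Let $g_i\in\SO(V_0)$ multiply $e_1,e_2,e_1',e_2'$ by $d_1,d_2,d_1^{-1},d_2^{-1}$ and fix the other basis vectors. For $\gamma\in J_i$ consider the matrix $g_i\gamma g_i^{-1}-1$. The four entries from $\{e_1,e_2'\}$ to $\{e_2,e_1'\}$ are bounded, and all other entries are $O(\epsilon_i^{1/2})$, uniformly in $\gamma$. Also
\[
 \mu(g_i\gamma g_i^{-1})\in2\cO_v,\qquad\mu(g_i\gamma_ig_i^{-1})=2.
\]

So the groups $g_iJ_ig_i^{-1}$ stay in a compact set. Any limit point as $i\to\infty$ is an isometry that fixes all basis vectors except
\[
 e_1\mapsto e_1+2ae_2+\beta_1e_1',\qquad e_2'\mapsto e_2'+\beta_2e_2+\beta_3e_1',
\]
with $a\in\cO_v$. Being an isometry forces $\beta_1=\beta_2=0$ and $\beta_3=-2a$, so the limit point is $z_a$. In particular $g_i\gamma_ig_i^{-1}\to z_1$. Now $K_v$ is an open neighborhood of $Z$ and $\chi$ is continuous. Hence for large $i$ we have $g_iJ_ig_i^{-1}\subset K_v$ and $\chi(g_i\gamma_ig_i^{-1})=1$. This is a contradiction.
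\end{proof}

\begin{proposition}\label{prp:tower}
Every finitely generated subgroup $\Gamma_0\subset\bH(F)\cap J_0K^v$ has a RFRS tower of $v$-adically open subgroups.
\end{proposition}

\begin{proof}
Given $\Gamma_j$, let $\Gamma_{j+1}$ be the intersection of the kernels of all $v$-adically continuous homomorphisms $\Gamma_j\to\kappa$ that lift to homomorphisms $\Gamma_j\to\cO$. By induction $\Gamma_j$ is finitely generated, so there are finitely many of these. Hence $\Gamma_{j+1}$ is open and of finite index. It contains the kernel of $\Gamma_j\to H_1(\Gamma_j;\Q)$, because $\cO$ is torsion-free.

Let $\overline\Gamma_j$ be the closure of $\Gamma_j$ in $J_0$, and suppose that $J=\bigcap_j\overline\Gamma_j$ is nontrivial. Take $g$ as in Lemma \ref{lem:contract}. By compactness, $g\overline\Gamma_jg^{-1}\subset K_v$ for some $j$. The group $\bH$ is simply connected and $\bH(F\otimes\R)$ is not compact, so $\bH(F)$ is dense in $\bH(\A_{F,f})$ \cite[Theorem 7.12]{PR}. Choose $g'\in\bH(F)\cap(K_vg\times K^v)$. Then $g'\Gamma_jg'^{-1}\subset\Gamma_K$. By Theorem \ref{thm:lift}, the continuous character
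\[
 \gamma\mapsto\chi(g'\gamma g'^{-1})=\chi(g\gamma g^{-1})
\]
of $\Gamma_j$ lifts to $\cO$. It therefore vanishes on $\Gamma_{j+1}$, and by continuity on $J$. This contradicts the choice of $g$. So $J$ is trivial, and so is $\bigcap_j\Gamma_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $v$ be as in \eqref{hyp}. Choose a CM extension $E/F$ in which neither $v$ nor any ramified place of $D$ splits. We first construct a hermitian space $(V',h)$ over $E$ and an embedding $\bG\subset\SU(V',h)$ with two properties:
\begin{enumerate}[label=(\alph*)]
 \item $h$ has signature $(n,1)$ at one real place and is positive definite at the others;
 \item $\bG(F_v)$ preserves an $F_v$-form $V_0'$ of $V'\otimes_FF_v$ on which $h$ is $F_v$-valued.
\end{enumerate}

In case (i), scale the quadratic form so that it has the signatures in (a), and extend scalars to $E$.

In case (ii) the field $E$ embeds in $D$. Write $D=E\oplus jE$, where $j^2=\beta\in F^\times$ and $je=\bar ej$. Let $V'$ be the right $D$-module carrying the skew-hermitian form, regarded as an $E$-space of dimension $n+1$. Write the form as $s_1+js_2$ with $s_1,s_2$ valued in $E$. Then $s_1$ is nondegenerate and skew-hermitian over $E$, so $h=\delta_0^{-1}s_1$ is hermitian for any purely imaginary $\delta_0\in E^\times$. The determinant over $E$ is the reduced norm, so $\bG\subset\SU(V',h)$.

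At a real place $V'$ is the complexified standard representation of $\bG$, which is irreducible. So $h$ is a real multiple of the standard invariant hermitian form there. Multiplying $\delta_0$ by an element of $F^\times$ with suitable signs gives (a).

For (b), note that $h(xj,yj)=\beta\,\overline{h(x,y)}$. By \eqref{hyp} we have $\beta=e\bar e$ for some $e\in E_v^\times$. Right multiplication by $je^{-1}$ is then an antilinear involution of $V'\otimes_FF_v$ that commutes with $\bG(F_v)$ and carries $h$ to $\bar h$. We let $V_0'$ be its fixed space.

Now let $V$ be the orthogonal sum of $V'$ and a diagonal hermitian space $\langle c_1,\dots,c_{n+1}\rangle$, on which $\bG$ acts trivially. By weak approximation we can choose totally positive $c_i\in F$ such that the quadratic form $\langle c_1,\dots,c_{n+1}\rangle$ over $F_v$ is isometric to $-V_0'$. Then $V_0=V_0'\oplus\langle c_1,\dots,c_{n+1}\rangle$ is split of dimension $2(n+1)\geq6$. We are in the setting of Subsection \ref{sec:unitary}, with $\bG\subset\bH$ and $\bG(F_v)\subset\SO(V_0)$.

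A sufficiently small congruence subgroup $\Gamma_0\subset\bG(F)$ lies in $J_0K^v$, and it is finitely generated. Proposition \ref{prp:tower} gives a RFRS tower of $v$-adically open subgroups of $\Gamma_0$, and these are congruence subgroups. Intersecting a RFRS tower with a subgroup gives a RFRS tower, which proves the last assertion. \qed

\begin{remark}\label{rem:hyp}
Assumption \eqref{hyp} is used only for (b). If $D_v$ is a division algebra, a long root element $z$ of $\bG(F_v)$ is not conjugate to any $z_a$ in the unitary group. Indeed, modulo its radical the form $h((z-1)x,y)$ is then a multiple of the norm form of $D_v$, which is anisotropic. So Theorem \ref{thm:lift} gives no information about $z$.
\end{remark}

\subsection{Proof of Corollaries \ref{cor:group} and \ref{cor:three}}

\begin{proof}[Proof of Corollary \ref{cor:group}]
A nontrivial finitely generated subgroup of $\Gamma_0$ lies in some $\Gamma_j$ but not in $\Gamma_{j+1}$. It has nonzero image in $H_1(\Gamma_j;\Q)$, so it maps onto $\Z$. Thus $\Gamma_0$ is locally indicable, and hence left-orderable \cite{BH}. This proves (a).

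The $\ell^2$-Betti numbers of a lattice in $\SO(n,1)$ vanish outside degree $n/2$ \cite{Luck}. By \cite[Theorem 5.3]{Kielak}, an infinite finitely generated RFRS group with $b_1^{(2)}=0$ has a finite index subgroup that maps onto $\Z$ with finitely generated kernel. The subgroup can be taken in the given tower; see \cite[\S1]{AS}. This proves (b).

By \cite[Theorem A]{Fisher}, a virtually RFRS group of type $\mathrm{FP}_n(\Q)$ with $b_i^{(2)}=0$ for $i\leq n$ virtually maps onto $\Z$ with kernel of type $\mathrm{FP}_n(\Q)$. Our groups have rational cohomological dimension at most $n$, so (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
Let $D'/k$ be the invariant quaternion algebra. By the exceptional isomorphism $A_1^2=D_2$ \cite[\S15.B]{KMRT}, the group $\operatorname{Res}_{k/F}\SL_1(D')$ is the spin group of an orthogonal involution on the corestriction of $D'$. The corestriction has degree $4$ and exponent at most $2$, so it is $M_2(D)$ for a quaternion algebra $D/F$. The local invariant of $D$ at a place is the sum of the invariants of $D'$ above that place. Hence $D$ splits at $v$ and at all real places.

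So $\operatorname{Res}_{k/F}\SL_1(D')$ is the double cover of a group $\bG$ as in Subsection \ref{sec:lattices} that satisfies \eqref{hyp}. Congruence subgroups pull back to congruence subgroups. Theorem \ref{thm:main} therefore gives a RFRS tower of congruence covers of $M$. By \cite[Theorem 5.1]{Agol}, all sufficiently deep covers in such a tower fiber over the circle; see \cite[\S1]{AS} for this formulation.
\end{proof}

%--------------------------------------------------------
\section{Examples}\label{sec:examples}

In this section we give explicit lattices without totally geodesic hypersurfaces to which the results apply.

\begin{example}
Let $D$ be the rational quaternion algebra generated by anticommuting elements $i,j$ with $i^2=-3$ and $j^2=5$. It ramifies exactly at $3$ and $5$. For $m\geq2$ consider the skew-hermitian form
\[
 \bar x_1iy_1+\cdots+\bar x_{m-1}iy_{m-1}+\bar x_mjy_m.
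\]
Over $\R$ each of the first $m-1$ terms corresponds to a definite binary quadratic form, all of the same sign, and the last term corresponds to an indefinite one. So $\bG(\R)=\SO(2m-1,1)$. Theorem \ref{thm:main} gives a $2$-adic congruence RFRS tower in every odd dimension $2m-1\geq3$.
\end{example}

\begin{example}
Let $D'$ be the quaternion algebra over $\Q(\sqrt{-1})$ that ramifies at $(2+\sqrt{-1})$ and $(3+2\sqrt{-1})$. It is not obtained by base change from $\Q$, so the corresponding closed hyperbolic $3$-orbifolds contain no immersed closed totally geodesic surface \cite[\S9.5]{MR}. The algebra is unramified above $2$. By Corollary \ref{cor:three}, each of these orbifolds has a fibered congruence cover.
\end{example}

%--------------------------------------------------------
\end{document}
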